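# Kinetic shock profiles are the shock layers of a gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** A kinetic shock profile is an exact traveling wave, whereas the shocks of a general flow form, change speed and collide. We prove that profiles nevertheless describe planar flows of small total variation governed by the hard-sphere Boltzmann equation or by the Landau equation with exponent $-1\le\gamma\le1$. Outside an initial layer and a bounded number of space-time discs of the size of the mean free path, such a flow is close, on the kinetic scale, to a Maxwellian or to a profile. The bound holds for all time and uniformly in the Knudsen number. In the Euler limit, each shock of the entropy solution is resolved by the profile with the same end states. Together with a theorem of Deng, Hani and Ma, this derives entropy solutions and the structure of their shocks from Newtonian hard-sphere dynamics. Earlier work on shock layers concerned Riemann data or non-interacting shocks.

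## 1. Introduction

Planar motions of a monatomic gas are described on large scales by the Euler equations
$$
\partial_tU+\partial_x\mathcal F(U)=0,\qquad U=(\varrho,\varrho\mathsf u,\mathsf E),\qquad \mathcal F(U)=(\varrho\mathsf u,\ \varrho\mathsf u^2+p,\ \mathsf u(\mathsf E+p)),\tag{1.1}
$$
where $p=\varrho\theta$ and $\mathsf E=\varrho(\mathsf u^2+3\theta)/2$. Data of small total variation generate a unique global entropy solution [5, 6, 13], which may contain infinitely many interacting shocks. The equations say nothing about the interior of these shocks. For that one turns to the kinetic equation
$$
\partial_tF+v_1\partial_xF=\kappa^{-1}Q(F,F),\qquad (x,v)\in\mathbb R\times\mathbb R^3,\tag{1.2}
$$
in which $\kappa$ is the Knudsen number.

Weak traveling waves of (1.2) were constructed by Caflisch and Nicolaenko [8] for the Boltzmann equation and by Albritton, Bedrossian and Novack [1] for the Landau equation. They are studied in the belief that they represent the shocks which actually occur in a gas. We justify this belief for general planar flows of small variation.

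We take for $Q$ either the hard-sphere operator, with kernel $((v-v_*)\cdot\omega)_+$, or the Landau operator
$$
Q(F,G)=\nabla_v\cdot\int |z|^{\gamma+2}\Big(I-\frac{z\otimes z}{|z|^2}\Big)\big(F(v_*)\nabla G(v)-G(v)\nabla F(v_*)\big)\,dv_*,\qquad z=v-v_*,
$$
with $-1\le\gamma\le1$. All distributions are even under $(v_2,v_3)\mapsto-(v_2,v_3)$, so there is no transverse flow.

Let $M[U]$ be the Maxwellian with moments $U$. Let $\mu=M[U_*]$ be the standard one, with $(\varrho,\mathsf u,\theta)=(1,0,1)$, and write $F=\mu+\sqrt\mu f$. We denote by $\|\cdot\|$ the norm of $L^2_v$, and by $D$ the space of $f$ with $\langle v\rangle^5\partial_v^\alpha f\in L^2_v$ for $|\alpha|\le2$. Initial data satisfy $f_0(-\infty)=0$ and are measured by
$$
\|f_0\|_\kappa=\sum_{j=1}^3\kappa^{j-1}\int_{\mathbb R}\|\partial_x^jf_0\|_D\,dx .
$$
For example, let $U_0$ have small total variation and $U_0(-\infty)=U_*$, and let $U_0^\kappa$ be its mollification at scale $\kappa$. Then $F_0=M[U_0^\kappa]$ has $\|f_0\|_\kappa\lesssim \mathrm{TV}(U_0)$. In general the data need not be local Maxwellians.

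A *weak profile* is a small nonconstant solution $\bar f(x-\sigma t)$ of (1.2) with $\kappa=1$; the norms are specified in Section 2. A *shock point* of an entropy solution is a point with $t>0$ at which its blow-ups converge in $L^1_{\rm loc}$ to an entropy-dissipating jump $(U_-,U_+)$ with some speed $s$.

**Theorem 1.1.** *There are $\delta_0,C>0$ with the following properties. If $\|f_0^\kappa\|_\kappa\le\delta\le\delta_0$, then (1.2) has a unique small global solution $f^\kappa$, and $\sup_t\int\|\partial_xf^\kappa\|\,dx\le C\delta$.*

*(i) **Resolution into profiles.** For each $\varepsilon>0$ there is $N$, depending only on $\varepsilon$ and $Q$, for which the following holds. Each solution has $N$ exceptional points in $[0,\infty)\times\mathbb R$. If $t\ge N\kappa$ and $(t,x)$ is at distance at least $N\kappa$ from these points, then*
$$
\sup_{|t'|,|y|\le1/\varepsilon}\big\|f^\kappa(t+\kappa t',x+\kappa y)-\bar f(y-\sigma t')\big\|\le\varepsilon ,
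$$
*where $\bar f$ is a weak profile with speed $\sigma$ or corresponds to a constant Maxwellian.*

*(ii) **Euler limit.** Suppose that $\kappa\to0$ and that the moments of $F_0^\kappa$ converge in $L^1_{\rm loc}$ to $U_0$. Let $U$ be the entropy solution of (1.1) with datum $U_0$. Then $\|\mu^{-1/2}(F^\kappa-M[U])\|\to0$ in $L^2_{\rm loc}([0,\infty)\times\mathbb R)$.*

*(iii) **Shock layers.** In (ii), every sequence $\kappa\to0$ has a subsequence along which the following holds at all but countably many shock points $(t_0,x_0)$ of $U$. There is a weak profile $\bar f$ joining $M[U_-]$ to $M[U_+]$, unique up to translation. For each $\varepsilon>0$ there is $r>0$ such that, for all small $\kappa$, some curve $X_\kappa$ satisfies*
$$
|X_\kappa(t)-x_0-s(t-t_0)|\le\varepsilon r,\qquad \sup_{|y|\le1/\varepsilon}\big\|f^\kappa(t,X_\kappa(t)+\kappa y)-\bar f(y)\big\|\le\varepsilon
$$
*for every $t$ with $|t-t_0|\le r$.*

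The number $N$ in (i) does not depend on the length of time considered. In particular, profiles are the large-time attractors of the flow.

**Corollary 1.2.** *Let $\kappa=1$ and $\|f_0\|_1\le\delta_0$. Consider any shock, with speed $s$, of the Riemann solution joining the moments of $F_0(\mp\infty)$, and let $\bar f$ be its profile. Then there is $X(t)=st+o(t)$ such that $f(t,X(t)+y)\to\bar f(y)$ in $L^2_v$ as $t\to\infty$, locally uniformly in $y$.*

The second theorem concerns particles. Let $U_0$ be $1$-periodic with mean density one, and put $F_0^\kappa=M[U_0^\kappa]$. Consider hard spheres of diameter $\mathfrak d$ on $\mathbb T^3$, which move freely between elastic collisions. Initially, a non-overlapping configuration $z_1,\dots,z_n$ has probability density proportional to $\frac1{n!}(\kappa\mathfrak d^2)^{-n}\prod_jF_0^\kappa(z_j)$. Let $\pi_t=\kappa\mathfrak d^2\sum_j\delta_{z_j(t)}$ be the empirical measure.

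**Theorem 1.3.** *For every $T>0$ there is $\delta_T>0$ with the following property. Suppose that $\|U_0-U_*\|_\infty$ and the variation of $U_0$ over a period are at most $\delta_T$. Then there is a function $\mathfrak d_0(\kappa)>0$ such that, as $\kappa\to0$ with $\mathfrak d\le\mathfrak d_0(\kappa)$,*
$$
\int_0^T\mathbb E\Big|\langle\pi_t,\psi\rangle-\iint\psi\,M[U(t,x_1)]\,dx\,dv\Big|\,dt\to0
$$
*for every bounded $\psi$. Moreover, the conclusion of Theorem 1.1(iii) holds for the particles when $t_0<T$: if $|\psi(y,v)|\le1$ and $\psi$ is supported in $|y|\le R\le1/\varepsilon$, then, uniformly for $|t-t_0|\le r$,*
$$
\mathbb E\Big|\frac1\kappa\Big\langle\pi_t,\psi\Big(\frac{x_1-X_\kappa(t)}\kappa,v\Big)\Big\rangle-\iint\psi\,(\mu+\sqrt\mu\bar f)\,dy\,dv\Big|\le2R\varepsilon+o(1).
$$

**Remark 1.4.** We do not treat large shocks, nor the Coulomb exponent $\gamma=-3$ of [1]. Our proof needs the mean free path to stay bounded at high velocities, and for the Landau operator this means $\gamma\ge-1$. The endpoint $\gamma=-1$ is the operator used in [1] as a regularization. In Theorem 1.3, the passage from particles to (1.2) is taken entirely from [11].

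### Comparison with existing mathematical literature

Weak profiles were constructed in [1, 8, 19, 23]. Their positivity and stability, and the center manifold on which they lie, were studied for hard spheres in [17, 18, 21].

The Euler limit before shocks goes back to Nishida [20] and Caflisch [7]. Yu [24] treated flows with finitely many non-interacting shocks. Huang, Wang, Wang and Yang [16], and recently Choe, Kang and Kim [10], treated Riemann solutions. These works insert the profiles into an ansatz and prepare the data accordingly. Here there is no ansatz, and the profiles are produced by the dynamics. Slemrod [22] has argued that the Euler limit might fail after shock formation, and Theorem 1.1 excludes this for our class of flows. Deng, Hani and Ma [11] derived the Euler equations from hard spheres as long as the solution is smooth.

For data of small variation, the fundamental result on dissipative approximations is that of Bianchini and Bressan [4] for artificial viscosity. It was extended to Jin–Xin relaxation in [3]. Chen, Kang and Vasseur [9] obtained the limit from the barotropic Navier–Stokes equations by another method.

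From [4] we take three ideas: following $f_x$ and $f_t$ together, the length and area functionals, and the transversal interaction estimate, which descends from Glimm [13]. In place of the center manifold decomposition of [4] we use spectral projections of a nonlocal flux operator. We also prove the length and area estimates without a maximum principle. The device which closes the macroscopic equations is the feedback term of data assimilation [2]. The boundedness of $v_1$ relative to the collision operator is the structure exploited in [19].

## 2. Outline

### 2.1. The perturbation equation

By scaling we take $\kappa=1$ unless stated otherwise. The equation is
$$
\partial_tf+v_1\partial_xf+Lf=\Gamma(f,f),\tag{2.1}
$$
where $\Gamma(f,g)$ is the symmetrization of $\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g)$ and $L=-2\Gamma(\sqrt\mu,\cdot)$.

Let $H$ be the even subspace of $L^2_v$. Let $V\subset H$ be the dissipation space: $L^2(\langle v\rangle dv)$ for hard spheres, and the space with Guo's norm $|\cdot|_\sigma$ for Landau. The operator $L$ is symmetric, with kernel $\mathbb U=\mathrm{span}\{1,v_1,|v|^2\}\sqrt\mu$. Let $P$ be the orthogonal projection onto $\mathbb U$. We have $P\Gamma=0$ and
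$$
\begin{gathered}
\langle Lf,f\rangle\ge c\|P^\perp f\|_V^2,\qquad \|Lf\|_{V^*}+\|v_1f\|_{V^*}\le C\|f\|_V,\\
\|\Gamma(f,g)\|_{V^*}\le C(\|f\|\,\|g\|_V+\|f\|_V\|g\|).
\end{gathered}\tag{2.2}
$$
See [12, 14] for hard spheres and [15] for Landau. In the Landau case the bound on $v_1$ holds because $|f|_\sigma^2\gtrsim\int\langle v\rangle^{\gamma+2}f^2$ and $\gamma\ge-1$. The maps $v_1,L:D\to H$ and $\Gamma:D\times D\to H$ are also bounded.

We identify the moments $U$ with $Pf$ and set $\mathfrak m(U)=\mu^{-1/2}(M[U]-\mu)$. The matrix $\mathsf A_0=Pv_1P$ on $\mathbb U$ has the simple eigenvalues $\lambda_i=-\sqrt{5/3},\,0,\,\sqrt{5/3}$.

### 2.2. The interaction estimate

Write $X=(t,x)$ and $w_a(X)=e^{-a|X|}$. On the square $X+[-1,1]^2$, intersected with the time interval under consideration, define
$$
\|z\|_{E(X)}=\|z\|_{L^\infty_tH^1_xH}+\|z\|_{L^2_tH^1_xV},\qquad \|s\|_{E'(X)}=\|s\|_{L^2_tH^1_xV^*}.
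$$
Since $H^1_x$ is an algebra, (2.2) gives
$$
\|\Gamma(f,z)\|_{E'(X)}\le C\|f\|_{E(X)}\|z\|_{E(X)}.\tag{2.3}
$$
A solution is called *small* if $\sup_X\|f\|_{E(X)}$ is small. Put
$$
\mathsf A(t)=\int\|f_x\|_{E(t,x)}\,dx+\sup_x\|f_t\|_{E(t,x)}.
$$
If $f$ vanishes at $x=-\infty$, then $\|f\|_{E(t,x)}+\|f(t,x)\|_V\le C\mathsf A(t)$. A weak profile is a nonconstant traveling wave for which $\sup\|\bar f\|_{E}+\sup\mathsf A\le C\delta_0$.

For two functions on $\mathbb R^2$, let $(y\wedge z)(Y,Y')=y(Y)\otimes z(Y')-z(Y)\otimes y(Y')$. Our measure of wave interaction is
$$
\mathsf W_R(X)=\sup_{Y,Y'\in B_R(X)}\|(f_x\wedge f_t)(Y,Y')\|_{H\otimes H}.
$$
It vanishes on traveling waves, whatever their speed.

**Proposition 2.1.** *If $\|f_0\|_1\le\delta\le\delta_0$, then (2.1) has a unique small global solution, and for every $R\ge1$*
$$
\sup_{t\ge0}\mathsf A(t)\le C\delta,\qquad \iint_{t\ge R+2}\mathsf W_R\,dX\le C_R\,\delta^2 .
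$$

In Section 3 we show that the moments $u$ of a linearized solution obey a closed equation $u_t+\partial_x(\mathcal Au)=0$. Here $\mathcal A$ is a bounded, exponentially localized operator on space-time, close to $\mathsf A_0$. Its spectral projections separate the three wave families. For $u$ built from $f_x$, the errors caused by the dependence of these projections on $f$ are controlled by $f_x\wedge f_t$.

Each family then solves a heat equation with a small nonlocal perturbation, which need not preserve positivity. In Section 4 we prove $L^1$ and interaction estimates for such equations, using the fact that the flux of a solution is again an approximate solution. Section 5 proves Proposition 2.1. Sections 6 and 7 deduce the theorems.

Throughout, $\beta>0$ is a decay rate which may decrease finitely many times. It never depends on the solution or on the time interval.

## 3. Reduction to scalar equations

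### 3.1. Local theory

Let $\mathcal L_f=\partial_t+v_1\partial_x+L-2\Gamma(f,\cdot)$, and let $\|z_0\|_{(y)}$ be the norm of $H^1([y-1,y+1];H)$.

**Lemma 3.1.** *(a) Let $T_0\ge1$, and let $\sup\|f\|_E$ be small depending on $T_0$. The Cauchy problem for $\mathcal L_fz=0$ on $[0,T_0]$ is uniquely solvable among functions with bounded $E$ norms. With $C,c$ independent of $T_0$,*
$$
\|z\|_{E(t,x)}\le C\int e^{-c|x-y|/T_0}\|z_0\|_{(y)}\,dy.\tag{3.1}
$$
*(b) If $\sup_y\|f_0\|_{(y)}$ is small, then (2.1) has a unique small solution on $[0,2]$. If $\|f_0\|_1$ is small, then, as long as the solution stays small, $f$ vanishes at $x=-\infty$ and $f_x,f_t$ solve $\mathcal L_fz=0$. Moreover $\mathsf A(0)\le C\|f_0\|_1$.*

*Proof.* First let $f=0$ and allow a source $s$. Pair the equation with $z$, and its $x$-derivative with $z_x$, using the weight $e^{-4c|x-x_0|/T_0}$. Transport contributes at most $CcT_0^{-1}\|z\|_V^2$. The microscopic part of this term is absorbed by (2.2), and the macroscopic part gives a bounded Gronwall factor. We obtain solvability and (3.1) with rate $2c$, with the additional term $C_{T_0}\iint e^{-2c|x-y|/T_0}\|s\|_{E'}$. By (2.3), a Neumann series gives (a), and a contraction gives the solution in (b).

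Apply (a) to $\mathcal L_{f/2}f=0$ to get the decay at $-\infty$, and to difference quotients to get the statements on derivatives. For the quotient in time, note that $f-f_0$ solves a linear equation with zero datum and source $-v_1f_0'-Lf_0+\Gamma(f_0,f_0)$. This source is $O(\|f_0\|_1)$ in the norms $\|\cdot\|_{(y)}$. ∎

The energy identity also shows that $f\in C^1_{t,x}H$. The difference of two small solutions $f,f'$ solves $\mathcal L_{(f+f')/2}z=0$. Iterating (3.1), we obtain finite speed of propagation in the form
$$
\|f-f'\|_{E(t,x)}\le C^{t+1}\int e^{-c|x-y|/2}\|f_0-f_0'\|_{(y)}\,dy.\tag{3.2}
$$

### 3.2. A closed equation for the moments

Let $(\tau,\zeta)$ be the symbols of $(\partial_t,\partial_x)$. A *tube* is a set $\{|\mathrm{Re}\,\tau|,|\mathrm{Re}\,\zeta|\le\beta\}$. Let $\phi$ be the space-time Gaussian mollifier with symbol $\hat\phi=e^{\tau^2+\zeta^2}$. Fix a small $\alpha>0$. Let $\tilde f$ be any function on $\mathbb R^2$ with $\sup\|\tilde f\|_E\le\delta_1$, where $\delta_1$ will be chosen last.

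**Lemma 3.2.** *The operator $\mathcal L_{\tilde f}+\alpha\phi^2P$ has an inverse $\mathcal G$ on functions with bounded local norms, and*
$$
\|\mathcal Gs\|_{E(X)}\le C\int w_\beta(X-Y)\|s\|_{E'(Y)}\,dY .
$$

*Proof.* We claim that the symbol $\tau+\zeta v_1+L+\alpha\hat\phi^2P:V\to V^*$ is bounded below, uniformly for imaginary $(\tau,\zeta)$. Otherwise there are frequencies and unit vectors $z_n\in V$ whose images tend to zero. Taking real parts gives $\|P^\perp z_n\|_V\to0$ and $\hat\phi^2\|Pz_n\|^2\to0$. Hence the frequencies tend to infinity, and a subsequence of $z_n$ converges to some $z\in\mathbb U\setminus\{0\}$. Dividing by the size of the frequency yields $(\omega+\xi v_1)z=0$ with $(\omega,\xi)\ne0$, which is impossible.

The adjoint has the same form, so the symbol is invertible. Since $v_1:V\to V^*$ is bounded, the inverse extends to a bounded analytic function on a tube. Plancherel's theorem with exponential weights gives the estimate in $L^2_tH^1_xV$ for $\tilde f=0$, and the local energy inequality gives it in $E$. Uniqueness follows by applying the estimate to cutoffs. A Neumann series based on (2.3) treats small $\tilde f$. ∎

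Let $\mathcal N=-\partial_x(1-\partial_x^2)^{-1}$, and define
$$
\mathcal Z=\alpha\mathcal G\phi,\qquad \mathcal J=\phi(Pv_1P^\perp-\alpha\mathcal NP)\mathcal G,\qquad 
\mathcal A=\mathsf A_0+\phi Pv_1P^\perp\mathcal Z+\alpha\mathcal N(1-\phi P\mathcal Z).
$$
The last term of $\mathcal A$ vanishes on solutions of $\mathcal L_{\tilde f}z=0$. Its purpose is to damp high frequencies. If $\mathcal L_{\tilde f}z=s$ and $u=\phi Pz$, then
$$
z=\mathcal Zu+\mathcal Gs,\qquad \phi Pv_1z=\mathcal Au+\mathcal Js,\qquad u_t+\partial_x\mathcal Au=\phi Ps-\partial_x\mathcal Js.\tag{3.3}
$$

### 3.3. Separation of the families

Call an operator *regular* if its kernel satisfies $|\nabla_X^k\mathcal K(X,Y)|\le C_kw_\beta(X-Y)$ for all $k$. Call it *local* if it is the sum of a regular operator and a convolution with a measure having an exponential moment. Products of local operators are local, and they are regular if one factor is. A symbol which is analytic and rapidly decreasing in a tube defines a regular operator.

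A superscript $0$ refers to $\tilde f=0$. By Lemma 3.2, $\mathcal A-\mathsf A_0-\alpha\mathcal N$ is regular, and $\mathcal A-\mathcal A^0$ is regular with constants $O(\delta_1)$.

**Lemma 3.3.** *For small $\alpha$, and then small $\delta_1$, there is a local operator $\ell$ with local inverse such that $a=\ell\mathcal A\ell^{-1}=\mathrm{diag}(a_1,a_2,a_3)$ in an eigenbasis of $\mathsf A_0$. It has the following properties.*

*(a) The difference $a_i-a_i^0$ is regular with constants $O(\delta_1)$. For $j\neq i$ and $|\sigma-\lambda_i|\le\frac12$, the operator $a_j-\sigma$ has a local inverse.*

*(b) Suppose that $\nabla\tilde f$ has bounded $E$ norms. For each $\mathcal O=\ell\mathcal A^j$ there is a bilinear map $\mathcal B$ such that $[\partial,\mathcal O]u=\mathcal B(\partial\tilde f,u)$ for both $\partial=\partial_t$ and $\partial=\partial_x$. It satisfies*
$$
|\nabla^k\mathcal B(y,u)|\le C_k\,(w_\beta*\|y\|_E)\,(w_\beta*|u|).\tag{3.4}
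$$

*(c) In a tube, $\hat a_i^0=\lambda_i-b_i\zeta+O(|\zeta|(|\tau|+|\zeta|))$ with $b_i>0$. For imaginary $(\tau,\zeta)$, the symbol $p_i=\tau+\zeta\hat a_i^0$ is bounded away from zero outside every neighborhood of the origin.*

*Proof.* Let $\tilde f=0$ and let $(\tau,\zeta)$ be imaginary. For $z=\hat{\mathcal Z}u$, the energy identity gives
$$
c\|P^\perp z\|_V^2+\alpha|\hat\phi Pz|^2\le\alpha|u|\,|\hat\phi Pz| .
$$
Thus $\Theta:=\hat\phi P\hat{\mathcal Z}$ has norm at most one, and $\hat{\mathcal A}^0=\mathsf A_0+O(\sqrt\alpha)$. The last estimate persists in a thin tube. We now fix $\alpha$.

On the circles $|\sigma-\lambda_i|=\frac12$, the symbol $(\sigma-\hat{\mathcal A}^0)^{-1}$ differs from $(\sigma-\mathsf A_0-\alpha\hat{\mathcal N})^{-1}$ by a rapidly decreasing symbol. The latter resolvent is a convolution with a measure, by a Neumann series. Hence $(\sigma-\mathcal A^0)^{-1}$ is local. By another Neumann series, so is $(\sigma-\mathcal A)^{-1}$.

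Let $\Pi_i$ be the corresponding Riesz projections of $\mathcal A$, and let $\pi_i$ be those of $\mathsf A_0$. Set $\ell=\sum\pi_i\Pi_i$. Then $\hat\ell^0-I$ is $O(\sqrt\alpha)$ and rapidly decreasing, so $\ell^{-1}$ is local. Since $\ell\Pi_i=\pi_i\ell$, the operator $a$ is diagonal. Also $\hat a_i^0-\lambda_i$ is $O(\sqrt\alpha)$ and differs from $\alpha\hat{\mathcal N}$ by a rapidly decreasing symbol. Part (a) follows by the same argument as for the resolvent.

For (b), we have $[\partial,\mathcal G]=2\mathcal G\Gamma(\partial\tilde f,\mathcal G\,\cdot)$, and hence $[\partial,\mathcal A]u=2\mathcal J\Gamma(\partial\tilde f,\mathcal Zu)$. This satisfies (3.4), by (2.3) and Lemma 3.2. The property passes to products, inverses and contour integrals by the Leibniz rule.

For (c), note that $P^\perp\hat{\mathcal Z}=0$ when $\zeta=0$, so that $\hat{\mathcal A}^0(\tau,0)=\mathsf A_0$. At the origin $\Theta=I$, and differentiation gives $\partial_\zeta\hat{\mathcal A}^0=-Pv_1L^{-1}P^\perp v_1P$. If $\psi_i$ is the $i$th unit eigenvector of $\mathsf A_0$, then
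$$
b_i=\langle L^{-1}P^\perp v_1\psi_i,P^\perp v_1\psi_i\rangle>0,
$$
because multiplication by $v_1$ has no eigenfunction. The function $(\hat a_i^0-\lambda_i)/\zeta$ is bounded and analytic, so its gradient is bounded in a smaller tube. This gives the expansion.

Next, applying $\hat\phi P$ to the equation for $\hat{\mathcal Z}u$ yields
$$
\tau+\zeta\hat{\mathcal A}^0=(\tau+\zeta\mathsf A_0+\alpha\hat\phi^2+\alpha\zeta\hat{\mathcal N})(I-\Theta).
$$
For imaginary frequencies, the first factor has positive real part. If $\Theta u=u$, then $z=\hat{\mathcal Z}u$ solves $(\tau+\zeta v_1+L)z=0$. Hence $P^\perp z=0$ and $(\tau+\zeta v_1)z=0$. Away from the origin this forces $z=0$ and $u=0$. So $p_1p_2p_3$ vanishes only at the origin. At infinity,
$$
p_i=\tau+\lambda_i\zeta+\frac{\alpha|\zeta|^2}{1+|\zeta|^2}+o(1),
$$
which stays away from zero. ∎

### 3.4. Parabolic form

Fix $i$ and put $\mathcal T=\partial_t+\partial_xa_i$. For large $\Lambda$, introduce the variables
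$$
t'=t/\Lambda^2,\qquad x'=(x-\lambda_it)/(\Lambda\sqrt{b_i}).\tag{3.5}
$$
Then $\Lambda^2\mathcal T=\tilde{\mathcal T}:=\partial_{t'}+\partial_{x'}\tilde a$, where $\tilde a=\Lambda b_i^{-1/2}(a_i-\lambda_i)$. We drop the primes in the rest of this subsection and in Section 4.

**Lemma 3.4.** *Given $\epsilon_0>0$, take $\Lambda$ large and then $\delta_1$ small. Then*
$$
\tilde ah=-h_x+eh+\mathcal M\tilde{\mathcal T}h.\tag{3.6}
$$
*Here $e$ is an integral operator whose kernel satisfies*
$$
|e(X,Y)|+|\partial_xe(X,Y)|\le\epsilon_0w_4(X-Y),\tag{3.7}
$$
*and $|s|+|\mathcal Ms|+|\partial_x\mathcal Ms|\le Cw_4*\sum_{k\le6}|\nabla^ks|$.*

*Proof.* We work in the tube of width $5$. By Lemma 3.3(c), the symbol of $\tilde a^0$ is $-\zeta+r$, where $|r|\le C\Lambda^{-1}|\zeta|(|\tau|+|\zeta|)$. The symbol $p=\tau-\zeta^2+\zeta r$ satisfies
$$
|p|\ge c\min(\Lambda^2,|\tau|+|\zeta|^2)-C,
$$
with $c,C$ independent of $\Lambda$. Indeed, when the original frequency is small, $\zeta r$ is a small multiple of $|\zeta|^2$. Otherwise we use the lower bound on $p_i$, which persists in a thin tube because $p_i$ is Lipschitz.

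Let $\Phi=K\exp((\tau^2+\zeta^2)/K^4)$, with $K$ large and fixed. Where $|\mathrm{Im}(\tau,\zeta)|\le K^2$, we have $\mathrm{Re}(p+\Phi)\ge1$ for large $\Lambda$. Elsewhere $|p|\ge3K$ and $|\Phi|\le2K$. Thus $\Psi=(p+\Phi)^{-1}$ is bounded by one.

Put $\mathcal K=\tilde a-\tilde a^0$ and $\mathcal M=r\Psi$. Since $1=\Psi\Phi+\Psi p$ and $ph=\tilde{\mathcal T}h-\partial_x\mathcal Kh$, we obtain (3.6) with
$$
e=r\Psi\Phi+(1-\mathcal M\partial_x)\mathcal K .
$$
Dividing the symbols $1$, $\mathcal M$ and $\zeta\mathcal M$ by $(100-\tau^2-\zeta^2)^3$ makes them integrable. Shifting contours then gives the bound on $\mathcal M$. The first part of $e$ has an $O(\Lambda^{-1})$ symbol with Gaussian decay. The second part is $O(\delta_1)$ for fixed $\Lambda$. It decays at rate at least $4$, since $\mathcal K$ decays at rate at least $5$ in the new variables. ∎

Fix a small $\vartheta>0$. To a scalar function $h$ we associate the pair $\mathbf h=(h,k)$, where $k=-\vartheta^{-1}\tilde ah$. Applying (3.6) to $h$ and to $k$, we find
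$$
|\mathbf h_t-\mathbf h_{xx}+\partial_x(e\mathbf h)|+|h_x-\vartheta k-eh|+|h_t-\vartheta k_x|\le w_4*\Sigma,\tag{3.8}
$$
with
$$
\Sigma=C\sum_{k\le6}\big(|\nabla^k\mathcal Th|+|\nabla^k\mathcal Ta_ih|\big).\tag{3.9}
$$

## 4. Scalar estimates

In this section $e$ is any scalar kernel satisfying (3.7). A *pair with defect $\Sigma$* is a smooth function $\mathbf h=(h,k)$, with values in $\mathbb R^d\times\mathbb R^d$ and integrable derivatives, which satisfies (3.8). A *weight* is a bounded function $\chi(t)>0$ with $|\chi'|\le\chi/2$.

**Proposition 4.1.** *There are absolute constants $\vartheta,\epsilon_0>0$ for which the following hold.*

*(a) **Length.** The function $m=|\mathbf h|$ satisfies $m_t-m_{xx}+\partial_x(em)\le\mathsf R$, where $\mathsf R\ge0$ and $\int\chi\mathsf R\le C\int\chi\Sigma$ for every nonincreasing weight $\chi$. In particular,*
$$
\int m(t_0,x)\,dx\le C\iint\min(1,e^{(t_0-t)/2})\,\Sigma\,dX .
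$$

*(b) **Area.** If $\mathbf g,\mathbf h$ are pairs with $d=1$ and first components $g,h$, then*
$$
\iint w_1(X-Y)\,|g\wedge h|\,dX\,dY\le C\Big(\|\Sigma_g\|_{L^1}\sup_t\|\mathbf h(t)\|_{L^1}+\|\Sigma_h\|_{L^1}\sup_t\|\mathbf g(t)\|_{L^1}\Big).
$$

*Proof.* Write $\mathbf h=mn$, where $n=(n_h,n_k)$ is a unit vector, fixed arbitrarily on $\{m=0\}$. Let
$$
M=w_1*m,\qquad \psi=(|n_k|-\tfrac14)_+,\qquad \mathsf Q=[1,2]\times[-1,1],\qquad \Omega(X)^2=\int_{\mathsf Q}|n(X+Y)-n(X)|^2\,dY .
$$
For a weight $\chi$, define the finite quantities
$$
\mathsf S=\int\chi\Sigma,\qquad \mathsf D=\int\chi m\Omega^2,\qquad \mathsf N=\int\chi m\psi^2,
$$
$$
\mathsf B=\iint\chi(X)\,w_4(X-Y)\,m(Y)\,|n(X)-n(Y)|^2\,dX\,dY .
$$
The heat flow will dissipate $\mathsf D$, and the perturbation will cost $\epsilon_0\mathsf B$. Steps 1–3 show that the first quantity controls the second.

*Step 1: $h$ varies slowly.* Let $G_r$ be the heat kernel. For $1\le r\le2$, Duhamel's formula gives
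$$
\mathbf h(X)=\int G_r(x-y)\,\mathbf h(t-r,y)\,dy+\int\mathcal E_r(X,Y)\,\mathbf h(Y)\,dY+O(w_4*\Sigma).\tag{4.1}
$$
Here $|\mathcal E_r|\le C\epsilon_0w_4(X-Y)$, and $\int\mathcal E_r(X,Y)\,dx=0$ because the perturbation is in divergence form. Averaging Duhamel's formula in $r$ and differentiating it in $x$, we get
$$
|\mathbf h|+|\mathbf h_x|\le Cw_4*(m+\Sigma).\tag{4.2}
$$
If $\epsilon_0\le\vartheta$, the last two relations in (3.8) now give $|\nabla h|\le Cw_4*(\vartheta m+\Sigma)$. Integrate along rays, and use that $\big((1+|Y|^{-1})w_1\big)*w_4\le Cw_1$. This yields
$$
\int w_1(Y)\,|h(X+Y)-h(X)|\,dY\le C\vartheta M(X)+C\,(w_1*\Sigma)(X).\tag{4.3}
$$
Considering separately the cases $|n_k|\le\frac12$ and $|n_k|>\frac12$, we see that $m\le2|h|+16m\psi^2$. Convolve this with $w_1$, use (4.3), and fix $\vartheta$ small. We obtain
$$
M\le Cm+Cw_1*(m\psi^2+\Sigma).\tag{4.4}
$$

*Step 2: the mass where $k$ is not small.* Let $J(n)=\psi(n)^2n_k$. Then
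$$
J(n)\cdot k\ge m\psi^2/16,\qquad |J(n')-J(n)|\le C\big(\psi(n)|n'-n|+|n'-n|^2\big).
$$
Choose a smooth probability density $\varphi$ supported in $\mathsf Q$, and put $\xi(X)=\int\varphi(Y)J(n(X+Y))\,dY$. Then
$$
|\xi-J(n)|+|\xi_x|\le C(\psi\Omega+\Omega^2).
$$
Multiply the relation $\vartheta k=h_x-eh+O(w_4*\Sigma)$ by $\chi\xi$ and integrate by parts:
$$
\frac\vartheta{16}\mathsf N\le C\int\chi m(\psi\Omega+\Omega^2)+\epsilon_0\int\chi\,|\xi|\,(w_4*m)+C\mathsf S .
$$
Since $\psi(n(X))^2\le2\psi(n(Y))^2+2|n(X)-n(Y)|^2$, the middle term is at most $C\epsilon_0(\mathsf N+\mathsf B)$. For small $\epsilon_0$, the Cauchy–Schwarz inequality gives
$$
\mathsf N\le C(\mathsf D+\epsilon_0\mathsf B+\mathsf S).\tag{4.5}
$$

*Step 3: from short to long distances.* Put $\mathsf i(Y)^2=\int\chi M\,|n(X+Y)-n(X)|^2\,dX$. By (4.4),
$$
\int_{\mathsf Q}\mathsf i^2\le C(\mathsf D+\mathsf N+\mathsf S).
$$
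The function $\log(\chi M)$ is $\frac32$-Lipschitz. Therefore
$$
\mathsf i(Y+Y')\le\mathsf i(Y)+e^{3|Y|/4}\mathsf i(Y'),\qquad \mathsf i(-Y)\le e^{3|Y|/4}\mathsf i(Y).
$$
If $|Y|\le\frac14$, write $Y=(Y+Y')-Y'$ and average over $Y'$ in the middle of $\mathsf Q$. This gives $\mathsf i(Y)^2\le C\int_{\mathsf Q}\mathsf i^2$. By iteration, $\mathsf i(Y)^2\le Ce^{3|Y|/2}\int_{\mathsf Q}\mathsf i^2$ for all $Y$.

Since $m\le CM+Cw_1*\Sigma$ by (4.2), we conclude that $\mathsf B\le C(\mathsf D+\mathsf N+\mathsf S)$. Together with (4.5), this proves, for every weight,
$$
\mathsf B+\mathsf N\le C(\mathsf D+\mathsf S).\tag{4.6}
$$

*Step 4: dissipation.* Take the scalar product of (4.1) with $n(X)$, and use
$$
n(X)\cdot\mathbf h(Y)=m(Y)-\tfrac12m(Y)|n(X)-n(Y)|^2.\tag{4.7}
$$
Let $\mathsf m(t)=\int m\,dx$. After integration in $x$, the term $\mathcal E_rm$ disappears, and
$$
\mathsf m(t)-\mathsf m(t-r)+\mathsf d_r(t)\le\mathsf r(t).\tag{4.8}
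$$
Here
$$
\mathsf d_r(t)=\tfrac12\iint G_r(x-y)\,m(t-r,y)\,|n(t,x)-n(t-r,y)|^2\,dx\,dy ,
$$
and $\mathsf r\ge0$ satisfies $\int\chi\mathsf r\le C(\epsilon_0\mathsf B+\mathsf S)$. Note that $\mathsf D\le C\int_1^2\!\int\chi\mathsf d_r\,dt\,dr$.

If $\chi$ is nonincreasing, the first two terms of (4.8) have a nonnegative integral against $\chi$. Hence $\mathsf D\le C(\epsilon_0\mathsf B+\mathsf S)$. For small $\epsilon_0$, (4.6) gives $\mathsf B\le C\mathsf S$. Kato's inequality and (4.7) now prove (a), with
$$
\mathsf R(X)=\epsilon_0\int w_4(X-Y)\,m(Y)\,|n(X)-n(Y)|^2\,dY+(w_4*\Sigma)(X).
$$

*Step 5: area.* Index the components of $\mathbf g$ and $\mathbf h$ by $0,1$, and let
$$
Z_{ab}(X,Y)=g_a(X)h_b(Y)-h_a(X)g_b(Y),\qquad Y=(s,y).
$$
Then $Z_{ab}(X,Y)=-Z_{ba}(Y,X)$. For fixed $Y$, the function $((Z_{0b})_b,(Z_{1b})_b)$ of $X$ is a pair with $d=2$ and defect
$$
\Sigma_Y=|\mathbf h(Y)|\,\Sigma_g+|\mathbf g(Y)|\,\Sigma_h .
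$$
We use the weight $\chi(t)=e^{-|t-s|/2}$ for this pair. Bars will denote integrals over $Y$. Then $\bar{\mathsf S}$ is bounded by the right side of (b).

Integrate (4.8) in $y$, and write $\mathsf m(t,s)$, $\mathsf d_r(t,s)$, $\mathsf r(t,s)$ for the results. The function $\mathsf m(t,s)$ is symmetric. Adding the inequalities at $(t,s)$ and at $(s,t-r)$ gives
$$
\mathsf m(t,s)-\mathsf m(t-r,s-r)+\mathsf d_r(t,s)\le\mathsf r(t,s)+\mathsf r(s,t-r).
$$
Multiply by $e^{-|t-s|/2}$ and integrate. The first two terms cancel, so $\bar{\mathsf D}\le C(\epsilon_0\bar{\mathsf B}+\bar{\mathsf S})$. By (4.6), $\bar{\mathsf N}\le C\bar{\mathsf S}$.

Consider the set where $Z_{10}^2+Z_{11}^2\ge|Z|^2/4$, and its mirror image, where $Z_{01}^2+Z_{11}^2\ge|Z|^2/4$. Their union contributes at most $32\bar{\mathsf N}$ to $\iint w_1(X-Y)|Z|$. Outside the union, $|Z|\le\sqrt2\,|Z_{00}|$. Finally $Z_{00}(Y,Y)=0$, so (4.3) at $X=Y$ gives
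$$
\iint w_1(X-Y)\,|Z_{00}|\le C\vartheta\iint w_1(X-Y)\,|Z|+C\bar{\mathsf S}.
$$
The constant in front of $\vartheta$ is absolute. With $\vartheta$ chosen small in Step 1, we conclude that $\iint w_1|Z|\le C\bar{\mathsf S}$. ∎

## 5. Proof of the interaction estimate

We return to the original variables. Suppose that $f$ solves (2.1) on $[0,T]$, that $T\ge4$, and that $\mathsf A\le\delta_1$ there. Constants may depend on $\Lambda$, which is fixed in Step 2, but not on $T$ or $\delta_1$.

*Step 1: the equations of the three families.* Choose $\chi_0\in C_c^\infty(0,T)$ equal to one on $[\frac12,T-\frac12]$. Choose $\chi_1\in C_c^\infty(\frac12,T-\frac12)$ equal to one on $[1,T-1]$. Apply Section 3 with $\tilde f=\chi_0f$. The function $\chi_1f_x$ solves $\mathcal L_{\tilde f}z=s$, where $s=\chi_1'f_x$. Set
$$
u=\phi P(\chi_1f_x),\qquad h=\ell u,\qquad \mathsf e(t)=e^{-\beta|t|}\mathsf A(0)+e^{-\beta|t-T|}\mathsf A(T).
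$$
All derivatives of $a^jh$ are integrable on $\mathbb R^2$, and $\sup_t\|a^jh(t)\|_{L^1}\le C\delta_1$ for $j\le3$.

The conservation laws give $\phi P(\chi_1f_t)=-\phi Pv_1(\chi_1f_x)$. Applying (3.3) to $\chi_1f_x$ and to $\chi_1f_t$, we obtain
$$
\partial_x\tilde f=\mathcal Zu+y_1,\qquad \partial_t\tilde f=-\mathcal Z\mathcal Au+y_0,\tag{5.1}
$$
where
$$
\int\|y_1\|_{E(t,x)}\,dx+\sup_x\|y_0\|_{E(t,x)}\le C\mathsf e(t).
$$
Let $\mathcal T=\partial_t+\partial_xa$ and $\mathcal O=\ell\mathcal A^j$, with $j=0,1,2$. By (3.3) and Lemma 3.3(b),
$$
\begin{aligned}
\mathcal T(a^jh)={}&\mathcal O(\phi Ps-\partial_x\mathcal Js)+\mathcal B(y_0,u)+\mathcal B(y_1,\mathcal Au)\\
&+\big[\mathcal B(\mathcal Zu,\mathcal Au)-\mathcal B(\mathcal Z\mathcal Au,u)\big].
\end{aligned}\tag{5.2}
$$
The following bounds hold for each term together with its derivatives up to order six. The first term has $L^1_x$ norm at most $C\mathsf e(t)$. The next two have $L^1(\mathbb R^2)$ norm at most $C\delta_1^2$.

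By (3.4), the bilinear map $\mathcal B(\mathcal Z\,\cdot,\cdot)$ has a kernel which is bounded, with its $X$-derivatives, by $Cw_\beta(X-Y)w_\beta(X-Y')$. The bracket in (5.2) is this kernel applied to
$$
u\wedge\mathcal Au=(\ell^{-1}\otimes\ell^{-1})(h\wedge ah).
$$
After decreasing $\beta$, the $W^{6,1}$ norm of the bracket is therefore at most $C\mathcal W$, where
$$
\mathcal W=\iint w_\beta(Y-Y')\,|h\wedge ah|\,dY\,dY'<\infty .
$$
In particular,
$$
\mathcal S:=\sum_{j\le2}\|\mathcal T(a^jh)\|_{W^{6,1}(\mathbb R^2)}\le C(\delta_1+\mathcal W).\tag{5.3}
$$

*Step 2: interactions.* We claim that $\mathcal W\le C\delta_1\mathcal S$. The rate $\beta$ does not depend on $\Lambda$. For large $\Lambda$, the function $w_\beta$ is thus dominated by $w_1$ written in the variables (3.5). The diagonal entries $h_i\wedge a_ih_i$ are then estimated by Proposition 4.1(b), applied to the pairs associated with $h_i$ and $a_ih_i$.

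An off-diagonal entry is at most $Cm_i(X)m_j(Y)$, where $m_i$ is the length of the pair associated with $h_i$. In the original variables, Proposition 4.1(a) reads
$$
\partial_tm_i+\lambda_i\partial_xm_i-b_i\partial_x^2m_i+\partial_x(e_im_i)\le\mathsf R_i,\qquad\|\mathsf R_i\|_{L^1}\le C\mathcal S .
$$
With $\varsigma=\Lambda^{-3}$, we have $\int|e_i(X,Y)|e^{2\varsigma|X-Y|}\,dX\le C_0/\Lambda$, where $C_0$ is independent of $\Lambda$.

Let $\Xi=e^{-\varsigma|t-s|}\,\Upsilon(x-y)$, where $\Upsilon\ge0$ is bounded and $\Upsilon'(r)=-\mathrm{sgn}(\lambda_i-\lambda_j)e^{-\varsigma|r|}$. Test the inequality for $m_i(X)$ against $\Xi m_j(Y)$, test the one for $m_j(Y)$ against $\Xi m_i(X)$, and add. Since $\Xi_t+\Xi_s=0$, we get
$$
\big(|\lambda_i-\lambda_j|-2C_0\Lambda^{-1}-(b_i+b_j)\varsigma\big)\iint e^{-\varsigma(|t-s|+|x-y|)}m_i(X)m_j(Y)\le C\delta_1\mathcal S .
$$
We fix $\Lambda$ large, and the claim follows. Combining it with (5.3), we find for small $\delta_1$ that
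$$
\mathcal W\le C\delta_1^2.\tag{5.4}
$$

*Step 3: closing the estimate.* By (5.2) and (5.4), the defect (3.9) of $h_i$ is the sum of two terms. One has $L^1_x$ norm at most $C\mathsf e(t)$, and the other has $L^1(\mathbb R^2)$ norm at most $C\delta_1^2$. Proposition 4.1(a) gives, for some $\beta'>0$ and all $t\in\mathbb R$,
$$
\|h(t)\|_{L^1}\le C\big(\mathsf A(0)+\delta_1^2+\min(1,e^{-\beta'(T-t)})\,\mathsf A(T)\big).
$$
By (5.1), $\mathsf A(t)$ satisfies the same bound for $2\le t\le T-2$, after decreasing $\beta'$.

On the other hand, (3.1) gives $\mathsf A(T)\le CT_0\mathsf A(T-T_0)$ for any $T_0\ge2$, once $\delta_1$ is small depending on $T_0$. Hence, for $T\ge T_0+2$,
$$
\mathsf A(T)\le CT_0\big(\mathsf A(0)+\delta_1^2\big)+CT_0e^{-\beta'T_0}\mathsf A(T).
$$
Fix $T_0$ so that the last coefficient is at most $\frac12$. Then
$$
\mathsf A(T)\le C_1(\delta+\delta_1^2).
$$
For $T\le T_0+2$ this follows directly from Lemma 3.1.

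Take $\delta_1=K\delta$, with $K$ large and $\delta$ small. Then $\mathsf A(T)\le2C_1\delta$. Lemma 3.1 extends the solution to time $T+1$ with $\mathsf A\le\delta_1$. By induction the solution is global and $\mathsf A\le C\delta$.

Finally, where $\tilde f=f$, (5.1) gives
$$
f_x\wedge f_t=-(\mathcal Z\otimes\mathcal Z)(u\wedge\mathcal Au)+f_x\wedge y_0-y_1\wedge\mathcal Z\mathcal Au .
$$
The $E$ norm controls the $L^\infty_{t,x}H$ norm. By (5.4), the integral of $\mathsf W_R$ over $R+2\le t\le T-R-2$ is at most $C_R\delta^2$. Letting $T\to\infty$ proves Proposition 2.1. ∎

## 6. Shock layers

### 6.1. Entropy

Let $\eta(U)=\int M[U]\log M[U]\,dv$, and let $q$ be its flux. In orthonormal coordinates on $\mathbb U$, we have $\nabla^2\eta(0)=I$.

The next lemma applies to any solution obeying the first bound of Proposition 2.1, and to weak profiles. Put $U=Pf$ and $g=f-\mathfrak m(U)$. Let $\varphi\in C_c^\infty(\mathbb R^2)$, and suppose that $\varphi_\kappa(X)=\varphi(\kappa(X-X_0))$ is supported in the interior of the domain of $f$. Define
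$$
I=\|\varphi_\kappa f_x\|_{L^2V},\qquad G=\|\varphi_\kappa g\|_{L^2V},\qquad \mathcal P=\kappa\iint\big(\eta(U)\partial_t+q(U)\partial_x\big)(\varphi_\kappa^2)\,dX .
$$

**Lemma 6.1.** *For $\kappa\le1$, with $c,C$ independent of $\varphi$,*
$$
G\le CI+C_\varphi,\qquad cI^2-C_\varphi\le\mathcal P/\kappa\le CI^2+C_\varphi .
$$

*Proof.* We have $\|f\|_V\le C\delta$, $|\nabla U|\le C\|f_x\|_V$ and $\|\nabla\varphi_\kappa\|_{L^2}\le C_\varphi$. Since $L\mathfrak m=\Gamma(\mathfrak m,\mathfrak m)$, equation (2.1) becomes
$$
(\partial_t+v_1\partial_x)(U+g)+Lg=O(\delta)(\|f_x\|_V+\|g\|_V)\quad\text{in }V^*.\tag{6.1}
$$
Apply the symbol bound from Lemma 3.2 to $\varphi_\kappa f_x$. This gives
$$
I\le C\|\nabla\phi(\varphi_\kappa U)\|_{L^2}+C\delta I+C_\varphi .
$$
On $\mathbb U$ we have $\|(\omega+\xi v_1)U\|_{V^*}\ge c|(\omega,\xi)||U|$. By Plancherel's theorem and (6.1), the first term on the right is at most $CG+C\delta I+C_\varphi$. Thus $I\le CG+C_\varphi$.

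Pairing (6.1) with $\varphi_\kappa^2g$ gives
$$
-\iint\varphi_\kappa^2\langle v_1U_x,g\rangle=\iint\varphi_\kappa^2\langle Lg,g\rangle+O(\delta)(IG+G^2)+O_\varphi(G).\tag{6.2}
$$
In particular, $G\le CI+C_\varphi$. Finally, the conservation laws imply
$$
\partial_t\eta+\partial_x(q+\nabla\eta\cdot Pv_1g)=\nabla^2\eta\,U_x\cdot Pv_1g .
$$
So $\mathcal P/\kappa$ equals the left side of (6.2) up to $O(\delta IG)+O_\varphi(G)$. The lemma follows from the coercivity of $L$. ∎

### 6.2. Rigidity and uniqueness of profiles

**Lemma 6.2.** *Let $f_n$ be solutions given by Proposition 2.1, and let $X_n=(t_n,x_n)$ with $t_n\to\infty$.*

*(a) A subsequence of $f_n(X_n+\cdot)$ converges, together with its first derivatives, in every norm $E(X)$ to a solution $\bar f$ on $\mathbb R^2$.*

*(b) If $\mathsf W_R[f_n](X_n)\to0$ for every $R$, then $\bar f$ is a constant Maxwellian or a weak profile.*

*(c) The end states of a weak profile are Maxwellians, whose moments form an entropy-dissipating shock with the speed of the profile.*

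*Proof.* We write $f_n$ for the translates. By the Arzelà–Ascoli theorem, $Pf_n$ converges locally uniformly along a subsequence. The difference $f_n-f_m$ solves a linearized equation with a small background. Cut it off at times $\pm S$ and use the first identity in (3.3). This gives
$$
\|f_n-f_m\|_{E(X)}\le C\,\big(w_\beta*|P(f_n-f_m)|\,\mathbf 1_{|t|\le S}\big)(X)+C_Xe^{-\beta S}.
$$
So $f_n$ converges in $E(X)$. The same argument applies to $\partial(f_n-f_m)$, whose equation has the additional source $2\Gamma(f_n-f_m,\partial f_m)$. This proves (a).

In (b), the limit satisfies $\bar f_x\wedge\bar f_t=0$ at all pairs of points. If $\bar f_x\not\equiv0$, this means that $\bar f_t=-\sigma\bar f_x$ with a constant $\sigma$. If $\bar f_x\equiv0$, then $P\bar f_t=0$, and $\bar f_t=0$ by (3.3). A small constant solution has $g=0$, by (6.1) and coercivity.

In (c), the derivative $\bar f'$ is integrable, so the limits at $\pm\infty$ exist. They are constant solutions, and hence Maxwellians. The flux $Pv_1\bar f-\sigma P\bar f$ is constant, which gives the Rankine–Hugoniot conditions. Let $\kappa\to0$ in Lemma 6.1, with $\varphi(0)\ne0$. Then $\kappa I^2$ tends to a positive multiple of $\int\|\bar f'\|_V^2$, so the jump strictly dissipates entropy. ∎

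**Lemma 6.3.** *Two weak profiles with the same end states are translates of each other.*

*Proof.* The profiles $\bar f_0,\bar f_1$ have the same speed $\sigma=\lambda_i+O(\delta_0)$ and the same flux. For $y\in\mathbb R$, put
$$
z=\bar f_0-\bar f_1(\cdot+y),\qquad \tilde f=\tfrac12\big(\bar f_0+\bar f_1(\cdot+y)\big),\qquad h=\ell\phi Pz .
$$
Then $\mathcal L_{\tilde f}z=0$ and $Pv_1z=\sigma Pz$. By (3.3), $ah=\sigma h$, so $h_j=0$ for $j\neq i$ by Lemma 3.3(a).

The function $h_i$ depends only on $x-\sigma t$, so $\mathcal Th_i=0$. Its pair has defect zero and satisfies $m\le2|h_i|$. The pointwise inequality (4.3) requires only boundedness. It shows that if $h_i$ vanishes at one point, then it vanishes identically. In that case $z=0$, by (3.3).

Now $h_i$ depends continuously on $(x-\sigma t,y)$. Evaluate it at $x-\sigma t=-y/2$ and let $y\to\pm\infty$. In both limits the background tends locally to the average of the two end states, while $z$ tends to their difference, with opposite signs. The two limits of $h_i$ are therefore opposite. They are nonzero because $\ell$ is invertible. Hence $h_i$ has a zero for some $y$. ∎

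### 6.3. Proof of Theorem 1.1

Existence and the variation bound follow from Proposition 2.1 by scaling.

*Part (i).* Let $\kappa=1$. By Lemma 6.2 and contradiction, there is $R=R(\varepsilon)$ such that the conclusion holds at every $X$ with $t\ge R+4$ and $\mathsf W_R(X)\le1/R$. If $\mathsf W_R(X)>1/R$, then $\mathsf W_{R+1}>1/R$ on $B_1(X)$. By Proposition 2.1, there are at most $RC_{R+1}$ such points at mutual distance greater than $2$. A maximal family of them gives the exceptional set.

*Part (ii).* We use the following theorem of Bressan and Guerra [6]. Consider a strictly hyperbolic system with genuinely nonlinear or linearly degenerate fields and a strictly convex entropy. An entropy weak solution which is continuous in time in $L^1$, and takes values in the domain of the standard semigroup, is a trajectory of that semigroup. The domain contains all $L^1$ perturbations of the reference state with sufficiently small variation.

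Suppose first that $U_0-U_*\in L^1$. The moments $U^\kappa$ satisfy $\|\partial_xU^\kappa\|_{L^1_x}+\|\partial_tU^\kappa\|_{L^1_x}\le C\delta$. A subsequence therefore converges in $C_{\rm loc}([0,\infty);L^1_{\rm loc})$. The limit has variation at most $C\delta$, is Lipschitz in time in $L^1$, and has datum $U_0$.

In Lemma 6.1 the quantity $\mathcal P$ is bounded, so $\kappa^2G^2=O(\kappa)$. In macroscopic variables this says that $g\to0$ in $L^2_{\rm loc}$ for $t>0$. Hence the limit solves (1.1). It satisfies the entropy inequality because $\mathcal P\ge-C_\varphi\kappa$. By [6] it is the semigroup solution, so the whole family converges. Uniform boundedness extends the convergence up to $t=0$.

For general $U_0$, multiply $f_0^\kappa$ by a cutoff equal to one on a large interval. This increases $\|f_0^\kappa\|_\kappa$ by at most a fixed factor. By (3.2), it changes the solution on a given compact set by $O(e^{-c/\kappa})$. The entropy solution also has finite speed of propagation, and (ii) follows.

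*Part (iii).* Let $\nu_\kappa$ be the image under $X\mapsto\kappa X$ of the measure
$$
\sum_{R\ge1}2^{-R}C_R^{-1}\,\mathsf W_R\,\mathbf 1_{t\ge R+2}\,dX ,
$$
formed from the solution in kinetic variables. Its mass is at most $\delta^2$. Pass to a subsequence along which $\nu_\kappa$ converges vaguely. The limit has countably many atoms. Let $(t_0,x_0)$ be a shock point which is not one of them.

Suppose that the assertion fails for some $\varepsilon$. Choose $r_n\to0$, and then $\kappa_n$ very small, such that it fails for $(r_n,\kappa_n)$. Let $f_n$ be the corresponding solutions in kinetic variables. Put $X_n=(t_0,x_0)/\kappa_n$ and $\mathsf l_n=r_n/\kappa_n$. We can arrange that:

- $\mathsf l_n\to\infty$;
- $Pf_n(X_n+\mathsf l_n\,\cdot)$ converges in $L^1_{\rm loc}$ to the jump $(U_-,U_+)$ along $x=st$;
- for all $K$ and $R$,
$$
\int_{B_{K\mathsf l_n}(X_n)}\mathsf W_R[f_n]\,dX\to0.\tag{6.3}
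$$

*Step 1: finding a profile.* Apply Lemma 6.1 at scale $\mathsf l_n$, with $\varphi$ a standard cutoff of a disc of radius $\rho$. Then $\mathcal P$ tends to a limit which is at least $c_0\rho$, where $c_0>0$ depends on the jump. By Proposition 2.1,
$$
I^2/\mathsf l_n\le C\rho\,\delta\sup\|\partial_xf_n\|_{E(X)},
$$
where the supremum is over the support of the cutoff. This supremum is therefore bounded below independently of $\rho$.

Letting $\rho\to0$ slowly, we find points $X_n'=X_n+o(\mathsf l_n)$ at which $\|\partial_xf_n\|_{E(X'_n)}$ is bounded below. By (6.3) and Lemma 6.2, a subsequence of $f_n(X_n'+\cdot)$ converges to a weak profile $\bar f(x-\sigma t)$. After a bounded shift, there is a unit vector $\omega\in H$ with $\langle\bar f'(0),\omega\rangle=2c_1>0$.

*Step 2: following it.* Let $x=\xi_n(t)$ be the level curve of $\langle f_n,\omega\rangle$ through $X_n'$. Continue it in both time directions as long as $\langle\partial_xf_n,\omega\rangle\ge c_1$ on it, up to distance $2\mathsf l_n$ in time. Its speed is
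$$
\dot\xi_n=-\frac{\langle\partial_tf_n,\omega\rangle}{\langle\partial_xf_n,\omega\rangle},
$$
which is bounded. For $|Y|\le R$, this formula gives
$$
\Big\|\frac d{dt}f_n\big((t,\xi_n(t))+Y\big)\Big\|\le\frac{\mathsf W_R(t,\xi_n(t))}{c_1}\le\frac1{c_1}\int_{|x-\xi_n(t)|\le1}\mathsf W_{R+1}(t,x)\,dx .
$$
By (6.3), the translates of $f_n$ to points of the curve converge to $\bar f$, uniformly along the curve. By Lemma 6.2(a), so do their first derivatives. The constraint $\langle\partial_xf_n,\omega\rangle\ge c_1$ is thus never saturated. The curve exists on the whole time interval, and $\dot\xi_n\to\sigma$ uniformly.

*Step 3: identifying it.* The flux across the curve, $Pv_1f_n-\dot\xi_nPf_n$, converges uniformly to the constant flux of $\bar f$. Write this constant, in the variables of (1.1), as $\mathsf J$. Test the conservation laws at scale $\mathsf l_n$ on the region to the right of the curve, and pass to the limit using $g\to0$. It follows that, for the limiting jump, the right trace of $\mathcal F(U)-\sigma U$ on the line $x=\sigma t$ equals $\mathsf J$.

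If $\sigma\ne s$, the trace of $U$ on this line is $U_+$ for one sign of $t$ and $U_-$ for the other. Then $\mathcal F(U_+)-\mathcal F(U_-)=\sigma(U_+-U_-)$, which forces $\sigma=s$. So $\sigma=s$ in all cases, and $\mathsf J=\mathcal F(U_\pm)-sU_\pm$.

The mass flux through a shock is nonzero, so the equation $\mathcal F(U)-sU=\mathsf J$ reduces to a quadratic equation for the velocity. Its only solutions are $U_\pm$. By Lemma 6.2(c), $\bar f$ joins $M[U_-]$ to $M[U_+]$, in this order. It is unique by Lemma 6.3. The curves $\xi_n$, suitably shifted and rescaled, now have all the properties required in (iii). This is a contradiction. ∎

*Proof of Corollary 1.2.* Apply Theorem 1.1 to $f^\kappa(t,x)=f(t/\kappa,x/\kappa)$. The initial moments converge to Riemann data. The measures $\nu_\kappa$ are dilations of one finite measure, so they tend to zero on $\{t>0\}$. Thus (iii) holds at the point $(1,s)$ for the whole family. Take $t=1$ there, and let $\varepsilon\to0$ slowly. ∎

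## 7. Hard-sphere dynamics

We use the following consequence of [11, Theorem 1]. Fix $\kappa$ and $T$. Let $F\ge0$ be a solution of the hard-sphere Boltzmann equation on $[0,T]\times\mathbb T^3\times\mathbb R^3$, with total mass one. Suppose that $e^{b|v|^2}F$ and $e^{b|v|^2}\nabla_xF_0$ are bounded for some $b>0$. Then, as $\mathfrak d\to0$, the $j$th rescaled correlation function of the ensemble in Theorem 1.3 converges to $F^{\otimes j}$ in $L^1$, uniformly on $[0,T]$, for each fixed $j$.

*Proof of Theorem 1.3.* *Step 1: the periodic solution.* Cut off the periodic datum outside an interval of length $K(1+T)$, with $K$ large. The resulting datum has norm at most $CK(1+T)\delta_T$, so Theorem 1.1 applies to it when $\delta_T$ is small.

By (3.2), as long as the periodic solution remains small, it differs from this solution by $O(e^{-c/\kappa})$ on a period. Lemma 3.1 then continues it up to time $T$. It therefore satisfies Theorem 1.1(ii) and (iii) on $[0,T]$, and $\sup_{t,x}\|f\|\le C(1+T)\delta_T$.

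*Step 2: Gaussian bounds.* Let $|f|_3=\sup_{x,v}\langle v\rangle^3|f|$. The standard local theory in this norm gives a solution with $F\ge0$, which continues as long as $|f|_3$ is bounded and preserves regularity in $x$; see [12]. While it is small, it coincides with ours by Lemma 3.1.

Write $L=\nu(v)-\mathsf K$, where $\nu\asymp\langle v\rangle$. Grad's estimates [12] state that
$$
\|\mathsf Kf\|_{L^\infty_v}\le C\|f\|,\qquad |\mathsf Kf|\le C\langle v\rangle^{-4}|f|_3,\qquad |\Gamma(f,f)|\le C\nu\langle v\rangle^{-3}|f|_3^2 .
$$
Use the first for $|v|\le R$ and the second for $|v|>R$. Duhamel's formula then gives, uniformly in $\kappa$,
$$
\sup_t|f|_3\le C|f_0|_3+CR^3\sup_{t,x}\|f\|+CR^{-1}\sup_t|f|_3+C\sup_t|f|_3^2 .
$$
Fix $R$ large. By continuity, $|f|_3$ stays small on $[0,T]$. Hence $0\le F^\kappa\le C\sqrt\mu$. The required bound on $\nabla_xF_0^\kappa$ is immediate.

*Step 3: particles.* The mean and variance of $\langle\pi_t,\psi\rangle$ are expressed through the first two correlation functions, with a diagonal term $O(\kappa\mathfrak d^2\|\psi\|_\infty^2)$. By [11], we can choose $\mathfrak d_0(\kappa)$ such that, for $\mathfrak d\le\mathfrak d_0(\kappa)$ and all bounded $\psi$,
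$$
\sup_{t\le T}\ \mathbb E\Big|\langle\pi_t,\psi\rangle-\iint\psi F^\kappa(t)\,dx\,dv\Big|\le\kappa^2\|\psi\|_\infty .
$$
Since $\int\sqrt\mu\,|f|\,dv\le\|f\|$, both assertions now follow from Theorem 1.1(ii) and (iii). ∎
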